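# Uniform stability of higher rank lattices via central extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every higher rank lattice is uniformly flexibly stable in permutations, with a linear estimate. This settles a conjecture of Avni and Meiri. We deduce it from a structure theorem: for every unitarily invariant norm, every uniform almost representation of the lattice is close to a representation of its preimage in the universal central extension of the ambient group. It follows that the lattice is Ulam stable, and uniformly flexibly Hilbert–Schmidt stable, if and only if it satisfies the conclusion of Deligne's theorem on central extensions. That condition is automatic when there is no Hermitian factor.

## 1. Introduction

Let φ be a map from a group Γ to a group with a bi-invariant metric. Its *defect* is sup_{γ,γ′} d(φ(γγ′), φ(γ)φ(γ′)). Ulam's problem asks whether a map of small defect is uniformly close to a homomorphism. We consider three versions.

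- Γ is *Ulam stable* if this holds for U(n) with the operator norm, uniformly in n.
- Put ‖x‖₂ = (tr(x\*x)/n)^{1/2}. The group Γ is *uniformly flexibly Hilbert–Schmidt stable* if for every δ > 0 there is ε > 0 with the following property. For every φ: Γ → U(n) of ‖·‖₂-defect at most ε, there are a representation π: Γ → U(m), with n ≤ m ≤ (1+δ)n, and an isometry W: ℂⁿ → ℂᵐ such that ‖W\*π(γ)W − φ(γ)‖₂ ≤ δ for all γ.
- Γ is *uniformly flexibly stable in permutations* if the analogous statement holds for maps to Sym(n) and homomorphisms to Sym(m). We regard Sym(n) as a subgroup of Sym(m) and use d(θ,θ′) = #{i : θ(i) ≠ θ′(i)}/n.

### Previous results

Amenable groups have all three properties. This is due respectively to Kazhdan [Ka], to De Chiffre, Ozawa and Thom [DOT] (extending Gowers and Hatami [GH]), and to Becker and Chapman [BC].

For higher rank lattices, the best results were the following.

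**Permutations.** Becker and Chapman [BC] treated SL_r(𝒪), for r ≥ 3 and 𝒪 a ring of integers. They used bounded generation, which fails for anisotropic arithmetic groups [CRRZ]. Assuming the Generalized Riemann Hypothesis, Avni and Meiri treated certain S-arithmetic spin groups of anisotropic forms in at least 17 variables. They conjectured the result for all higher rank S-arithmetic groups [AM, §1.2].

**Unitary groups.** Burger, Ozawa and Thom [BOT] proved Ulam stability of SL_r(𝒪_S), r ≥ 3, again by bounded generation. Glebsky, Lubotzky, Monod and Rangarajan [GLMR] proved uniform stability for submultiplicative norms when the ambient group has their Property-G(Q₁,Q₂). This hypothesis excludes SL₃(ℝ), the Hermitian groups, and every group with a rank one factor. They raised the possibility that it is necessary, and they left the flexible Hilbert–Schmidt case open [GLMR, §7].

### Results

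Throughout, G = ∏ 𝐆ᵢ(Fᵢ) is a nonempty finite product. Each Fᵢ is a local field of any characteristic. Each 𝐆ᵢ is connected, simply connected, absolutely almost simple and Fᵢ-isotropic. Section 9 treats groups that are not simply connected.

We call a lattice Γ < G *higher rank* if its projection to every rank one factor is dense. This includes all irreducible lattices when the total rank is at least two, and all lattices when there is no rank one factor.

**Theorem A.** There is C = C(G) with the following property. Let Γ < G be a higher rank lattice, and let φ: Γ → Sym(n) have defect ε. Then there is a homomorphism h: Γ → Sym(n′) such that

n ≤ n′ ≤ (1+Cε)n and d(φ(γ), h(γ)) ≤ Cε for all γ ∈ Γ.

By strong approximation, this applies to all S-arithmetic subgroups of simply connected almost simple groups of S-rank at least two over global fields. It therefore proves the conjecture of Avni and Meiri. (Their statement has to be read as excluding reducible examples such as SL₂(ℤ) × SL₂(ℤ).) The proof uses neither the Riemann Hypothesis nor the congruence subgroup property.

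A *symmetric norm* is a norm on finite matrices of all sizes that is unchanged by adding zero rows or columns and by multiplying by unitaries. Every unitarily invariant norm on Mₙ(ℂ) extends to one: apply its gauge function to the n largest singular values. Examples are the operator norm and all multiples of Schatten norms.

Let φ and φ′ be maps from a group to U(n) and U(m); we allow m = 0. A *δ-equivalence* from φ to φ′ is a contraction T: ℂⁿ → ℂᵐ such that

‖1 − T\*T‖ ≤ δ,  ‖1 − TT\*‖ ≤ δ,  ‖φ′(γ)T − Tφ(γ)‖ ≤ δ for all γ.

Let p: G̃ → G be the universal topological central extension. Put Z = ker p and Γ̃ = p⁻¹(Γ). The group Z is finitely generated, and its rank is the number of real factors of Hermitian type. In Section 2 we define a word length |·| on G̃ for which all elements of G have lifts of uniformly bounded length.

**Theorem B.** There is C = C(G) with the following property. Let Γ < G be a higher rank lattice, and let φ: Γ → U(n) have defect ε in a symmetric norm. Then there are a representation π: Γ̃ → U(m) and a contraction T: ℂⁿ → ℂᵐ such that

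‖1 − T\*T‖ ≤ Cε,  ‖1 − TT\*‖ ≤ Cε,

‖π(γ)T − Tφ(p(γ))‖ ≤ Cε(1+|γ|) for all γ ∈ Γ̃.

**Theorem C.** For a higher rank lattice Γ < G, the following are equivalent.

- **(D)** Some finite index subgroup of Z acts trivially in every finite-dimensional unitary representation of Γ̃.
- **(L)** There is C such that, for every symmetric norm, every map Γ → U(n) of defect ε is Cε-equivalent to a representation of Γ.
- **(U)** Γ is Ulam stable.
- **(HS)** Γ is uniformly flexibly Hilbert–Schmidt stable.

If G has no real factor of Hermitian type, all four hold, with C depending only on G.

For submultiplicative norms, (L) gives a nearby representation of the same dimension (Section 7). So Theorem C contains the stability theorem of [GLMR] and shows that their hypothesis is not necessary. For example, it covers all lattices in SL₃(ℝ), and all irreducible lattices in SL₂(ℂ)² or SL₂(ℚ_p) × SL₂(ℚ_q).

If G is a Lie group and Γ is irreducible with finite congruence kernel, then (D) holds. Indeed, by Deligne's theorem [De], in the form stated in [BLSW, §2.5], a finite index subgroup of Z lies in every finite index subgroup of Γ̃. Finitely generated linear groups are residually finite, so (D) follows. This covers all non-uniform irreducible higher rank lattices in Lie groups [Ra], and all lattices in Sp_{2g}(ℝ), g ≥ 2 (see [BLSW, §1]).

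We do not prove (D) for those cocompact lattices with a Hermitian factor whose congruence subgroup property is open. For them, Theorem C shows that Ulam stability is equivalent to this consequence of Serre's conjecture. Theorems A and B have no exceptions.

### Method

The guiding idea comes from the work of Bader, Lubotzky, Sauer and Weinberger [BLSW] on pointwise Frobenius stability. One solves the problem on Γ̃, where the central obstruction disappears, and then descends to Γ by controlling the action of Z. Their cohomological vanishing does not apply to uniform stability, so we replace it by a direct argument.

As in [BM, GLMR], we induce φ to G and use amenability and the Mautner phenomenon. We correct the induced map on two opposite solvable subgroups by adapting the dilation method of [DOT]. We then make the two corrections agree on a split torus. A Bruhat decomposition argument in the style of Steinberg [St] shows that they generate an action of a central extension of G. Related uses of central extensions occur in cocycle rigidity [DK, Vi].

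Constants in O(·) depend only on G, unless we say otherwise.

## 2. The groups G and G̃

We use standard structure theory [BT; Ti; Ma, Chapter I]. Let A be the product of the groups of points of maximal split tori, and let 𝒩 be its normalizer. Let Φ be the set of non-divisible relative roots of all factors, with root groups U_β. Choose positive roots. This gives opposite unipotent groups N^± and solvable groups S^± = AN^±. The groups N⁺ and N⁻ generate G.

For a simple root α, put G_α = ⟨U_α, U_{−α}⟩ and 𝒩_α = G_α ∩ 𝒩. Let V_α^± be generated by the groups U_{±β} with β > 0 and β ≠ α. We need the following facts.

- G_α is perfect and normalizes V_α^±, and N^± = V_α^± U_{±α}.
- 𝒩_α maps onto {1, s_α} in the Weyl group, and

  G_α = U_α 𝒩_α U_α = U_α 𝒩_α U_{−α}.  (1)

- V_α⁺ and V_α⁻ generate G, unless α belongs to a rank one factor. In that case they generate the product of the other factors.

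We say that b *contracts* x if bʲxb⁻ʲ → e as j → +∞. Mautner's lemma says that, in a continuous unitary representation, a vector fixed by b is then fixed by x.

Choose a₀ ∈ A with |β(a₀)| < 1 for all β > 0, and w ∈ 𝒩 representing the longest Weyl element. Put a = a₀wa₀⁻¹w⁻¹. Then a^{±1} contracts N^±, and waw⁻¹ = a⁻¹.

For each simple root α, choose b_α ∈ A with α(b_α) = 1 and |β(b_α)| < 1 for all other simple roots β. Then b_α centralizes G_α, and b_α^{±1} contracts V_α^±.

Fix a higher rank lattice Γ. Let X = G/Γ = G̃/Γ̃, with its invariant probability measure.

**Lemma 2.1.** The elements a and b_α act ergodically on X.

*Proof.* By Mautner's lemma, an L² function invariant under one of these elements is invariant under G, or under the product of all factors except a rank one factor. Such a product acts ergodically, because Γ projects densely to the omitted factor. ∎

This is the only place where the higher rank hypothesis is used.

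We have G̃ = ∏ G̃ᵢ. For an Archimedean factor, G̃ᵢ is the universal cover. For a non-Archimedean factor it is a finite central extension [Mo, PR]. The group G̃ is perfect and Z is discrete.

Every continuous projective unitary representation of G lifts to a unique continuous unitary representation of G̃. On each factor, existence is the universal property. Perfectness shows that the lifts of different factors commute and that the lift is unique.

The group G acts on G̃ by conjugation. Put

Ñ^± = {g ∈ p⁻¹(N^±) : a^{±1} contracts g}.

**Lemma 2.2.**

1. The map p: Ñ^± → N^± is an isomorphism of topological groups.
2. The set Ñ⁺ ∪ Ñ⁻ generates G̃. We write |·| for the resulting word length.
3. There are r = r(G) and a Borel section λ: G → G̃ with |λ(g)| ≤ r for all g.
4. For each R, the set {z ∈ Z : |z| ≤ R} is finite.

*Proof.* (1) We treat Ñ⁺. It is a Borel subgroup that meets Z trivially. Given x ∈ N⁺, choose lifts g_j → e of aʲxa⁻ʲ. The elements a g_j a⁻¹ g_{j+1}⁻¹ lie in Z and tend to e, so they are trivial for large j. For such j, the element a⁻ʲg_j aʲ lies in Ñ⁺ and lifts x. Thus p is a continuous bijection. Its inverse is a Borel homomorphism, hence continuous.

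(2) The subgroup generated surjects onto G. It therefore contains [G̃,G̃] = G̃.

(3) Let ℓ be the word length on G for N⁺ ∪ N⁻. It is invariant under conjugation by A. By Baire's theorem it is bounded on compact sets. Let c ∈ 𝒩 represent a Coxeter element. Since c has no eigenvalue 1, the elements bcb⁻¹c⁻¹ with b ∈ A form a cocompact subgroup of A. They have length at most 2ℓ(c). Since AN⁺ is cocompact in G, the length ℓ is bounded, say by r. The σ-compact set {|g| ≤ r} then surjects onto G, and this surjection has a Borel section.

(4) It suffices to treat one real factor. The tuples in (N⁺ × N⁻)^R with product e form a real algebraic set, which has finitely many connected components. The product of their lifts to Ñ^± is a continuous function with values in the discrete group Z. So it has finite image. ∎

Fix a Borel section σ: X → G, and put σ̃ = λ∘σ. Define cocycles with values in Γ and Γ̃ by

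κ(g,x) = σ(gx)⁻¹gσ(x),  κ̃(g,x) = σ̃(gx)⁻¹gσ̃(x).

Then |κ̃(g,x)| ≤ |g| + 2r.

**Lemma 2.3.** Let τ be a unitary representation of Γ̃. Suppose that ‖τ(γ)ξ − ξ‖ ≤ δ for all γ ∈ Γ̃ with |γ| ≤ 6r. Then ξ is within δ of a Γ̃-invariant vector.

*Proof.* A commutator in G̃ depends only on the images of its entries in G. So every commutator has length at most 4r.

Choose lifts ã and w̃, and put c = ã w̃ ã⁻¹ w̃⁻¹. This element lifts a². Since w̃ã⁻¹w̃⁻¹ ∈ ãZ commutes with ã, we have cʲ = ãʲ w̃ ã⁻ʲ w̃⁻¹. Hence |cʲ| ≤ 4r for all j ∈ ℤ.

Realize the induced representation of G̃ on L²(X; H_τ) using κ̃. Every cʲ moves the constant function ξ by at most δ. The closed convex hull of its orbit therefore contains a c-fixed vector within δ of ξ. By Mautner's lemma this vector is fixed by Ñ^±, and so by G̃. Thus it is a constant function whose value is Γ̃-invariant. ∎

## 3. Hilbert bundles over X

A *module* is a separable Hilbert space H with a normal unital representation of L^∞(X). Equivalently, H is a direct integral of Hilbert spaces H_x over X. It has *bounded rank* if dim H_x is essentially bounded.

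An operator T: H → H′ has *degree* g ∈ G if Tf = (g·f)T for all f ∈ L^∞(X). It is then given by a measurable field T_x: H_x → H′_{gx}. A *covariant representation* of a closed subgroup of G is a strongly continuous unitary representation in which each g acts with degree g. For G̃ we require degree p(g).

Extend a symmetric norm to bounded operators, allowing the value ∞, by taking the supremum over finite-dimensional compressions. For an operator of some degree, put

⦀T⦀ = ess sup_x ‖T_x‖.

The usual properties of unitarily invariant norms [DOT, §2] hold fibrewise, and hence for ⦀·⦀. The norm is invariant under adjoints and monotone on positive operators. It does not increase under multiplication by contractions. Moreover,

⦀T\*T⦀ = ⦀TT\*⦀,  ⦀R\*T⦀ ≤ ½(⦀R\*R⦀ + ⦀T\*T⦀).  (2)

Among operators of a fixed degree, the balls of ⦀·⦀ are weak\* closed. To see this, embed the fibres measurably in ℓ². Then ‖T_x‖ is the supremum of |tr(RT_x)| over a countable set of finite matrices R. Each map T ↦ tr(RT_·) ∈ L^∞(X) is weak\* continuous. Consequently, for any mean 𝔼 and any bounded family of operators of the same degree,

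⦀𝔼_t T_t⦀ ≤ sup_t ⦀T_t⦀.  (3)

We define δ-equivalences between modules as before, using degree e contractions and ⦀·⦀. The adjoint of a δ-equivalence is a δ-equivalence in the opposite direction. Errors add under composition.

On a module of bounded rank, the degree e operators also carry the norm

‖k‖_{L²} = (∫ tr(k_x\* k_x) dx)^{1/2}.

A finite measurable frame shows that strong convergence implies convergence in this norm. So a covariant representation acts on these operators by conjugation, continuously and isometrically.

**Lemma 3.1.** Let ρ be a covariant representation of S^± on a module of bounded rank. Let b ∈ A act ergodically on X. Then the degree e operators commuting with ρ(b) form a finite-dimensional algebra, and they all commute with ρ(N^±).

*Proof.* For two such operators k and k′, the function tr(k_x\* k′_x) is b-invariant, hence constant. So an orthonormal family of them is orthonormal in almost every fibre. This bounds the dimension.

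The algebra is normalized by ρ(A). Therefore the operators k_j = Ad ρ(aʲ)(k) lie in a compact set. For v ∈ N⁺,

‖Ad ρ(v)(k) − k‖_{L²} = ‖Ad ρ(aʲva⁻ʲ)(k_j) − k_j‖_{L²} → 0.

For N⁻, use a⁻¹. ∎

## 4. An exact extension theorem

**Proposition 4.1.** Let ρ₊ and ρ₋ be covariant representations of S⁺ and S⁻ on the same module H of bounded rank. Suppose they agree on A. Then there is a covariant representation ρ̃ of G̃ on H such that ρ̃(g) = ρ_±(p(g)) for all g ∈ Ñ^±.

*Proof.* Write ρ for both representations. For s ∈ S^±, put s^ = (s, ρ(s)) ∈ G × U(H). Give U(H) the strong topology.

Let E be the group generated by the elements v^ with v ∈ N⁺ ∪ N⁻. It is normalized by b^ for every b ∈ A. Let q: E → G be the first projection, which is surjective. We identify K = ker q with a group of degree e unitaries.

The main task is to show that K is central in E. Put K₀ = K ∩ Z(E).

*Step 1: contraction groups.* For b ∈ A, let Con(b) be the subgroup of elements of E contracted by b^. Conjugation by ρ(b) preserves ‖k − 1‖_{L²}. Hence K ∩ Con(b) is trivial, and q is injective on Con(b).

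For a simple root α, let E_α be generated by the elements v^ with v ∈ U_α ∪ U_{−α}. It commutes with (b_α)^, so it normalizes Con(b_α^{±1}). The latter group contains v^ for all v ∈ V_α^±. Injectivity gives

x v^ x⁻¹ = (q(x) v q(x)⁻¹)^  for x ∈ E_α and v ∈ V_α^±.  (4)

Elements of K ∩ E_α commute with ρ(b_α). By Lemmas 2.1 and 3.1,

K ∩ E_α ⊂ K₀.  (5)

*Step 2: Bruhat decomposition.* Put E′ = E/K₀. Use primes for the images in E′ of E_α and of the lifts of N⁺, U_β and V_α⁺. By (5), q maps E′_α isomorphically onto G_α. It is also injective on (N⁺)′ and on every U′_β.

Let M be the subgroup of all m ∈ E′ such that q(m) ∈ 𝒩 and

m U′_β m⁻¹ = U′_{q(m)β} for all β ∈ Φ.

It contains M_α = E′_α ∩ q⁻¹(𝒩). Indeed, for β ≠ ±α the condition follows from (4). For β = ±α it follows from injectivity on E′_α.

The groups M_α generate a group that surjects onto the Weyl group. Every root in Φ is conjugate to a simple root. Hence the groups E′_α generate E′.

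Put Ω = (N⁺)′ M (N⁺)′. Let m ∈ M and let α be simple. One of the two groups m⁻¹U′_{±α}m lies in (N⁺)′. With that choice of sign, (1) and (4) give

E′_α (N⁺)′ m (N⁺)′ = (V_α⁺)′ E′_α m (N⁺)′ = (V_α⁺)′ U′_α M_α U′_{±α} m (N⁺)′ ⊂ Ω.

So Ω is stable under left multiplication by every E′_α, and Ω = E′.

*Step 3: centrality.* Write an element of K/K₀ as v₁mv₂, with v₁, v₂ ∈ (N⁺)′ and m ∈ M. Then q(m) ∈ 𝒩 ∩ N⁺ = {e}. So m normalizes each U′_β. Since q is injective on U′_β, it centralizes each U′_β. Thus m is central in E′. Also v₁v₂ = 1, by injectivity on (N⁺)′. Hence K/K₀ is central in E′.

For k ∈ K, the map x ↦ [k,x] is now a homomorphism E → K₀ that is trivial on K₀. The group E′ is generated by the perfect groups E′_α, so this homomorphism is trivial. Therefore K is central in E.

*Step 4: lifting.* The group K commutes with ρ(N^±). Since G is ergodic on X, the first paragraph of the proof of Lemma 3.1 shows that K spans a finite-dimensional commutative \*-algebra. This algebra is normalized by ρ(a). Choose l ≥ 1 such that ρ(aˡ) commutes with all its minimal projections.

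Work on the range H₁ of one of these projections. There K acts by scalars, so we obtain a homomorphism G → PU(H₁). Its composite with the surjective multiplication map (N⁺ × N⁻)^r → G is continuous. So preimages of closed sets are σ-compact. The homomorphism is therefore Borel, and hence continuous.

Let ρ̃ be its lift to G̃. It is covariant. Uniqueness of lifts gives

ρ(aˡ) ρ̃(g) ρ(aˡ)\* = ρ̃(aˡga⁻ˡ).

For g ∈ Ñ⁺ we have ρ̃(g) = ζρ(p(g)) for a scalar ζ. Conjugate by ρ(a^{lj}) and let j → ∞. This gives ζ = 1. The case of Ñ⁻ is symmetric. Finally, take the direct sum over the minimal projections. ∎

## 5. Correction on a solvable subgroup

Let φ: Γ → U(n) have defect ε in a symmetric norm. On H₀ = L²(X; ℂⁿ), let u(g) be the degree g unitary with field u(g)_x = φ(κ(g,x)). Then

⦀u(gh) − u(g)u(h)⦀ ≤ ε for all g, h ∈ G.  (6)

**Proposition 5.1.** Let S be S⁺ or S⁻. There is a 9ε-equivalence from u|_S to a covariant representation of S on a module of bounded rank.

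*Proof.* Let 𝔼 be a left invariant mean on the solvable group S, regarded as a discrete group.

*The dilation.* Give the bounded functions S → H₀ the semi-inner product 𝔼_t⟨ξ(t), η(t)⟩, and pass to the Hilbert completion. For s ∈ S, f ∈ L^∞(X) and v ∈ H₀, define

(ρ(s)ξ)(t) = ξ(s⁻¹t),  (fξ)(t) = (t⁻¹·f)ξ(t),  (Jv)(t) = u(t)\*v.

Then ρ is a unitary representation with ρ(s)f = (s·f)ρ(s). The map J is an isometry that commutes with L^∞(X).

Let 𝒦 be the closed span of ρ(S)JH₀. The algebra L^∞(X) acts normally on each subspace ρ(s)JH₀, and hence on 𝒦. Put

ψ(s) = J\*ρ(s)J = 𝔼_t u(t)u(s⁻¹t)\*.

By (3) and (6), ⦀ψ(s) − u(s)⦀ ≤ ε. Since ψ(s) is a contraction,

⦀1 − ψ(s)ψ(s)\*⦀ ≤ 2ε,  ⦀1 − ψ(s)\*ψ(s)⦀ ≤ 2ε.  (7)

*Continuity.* Let X_s = {x : κ(s,x) = e}. Translation is continuous in L¹(G). Applied to the indicator function of σ(X), this shows that the measure of X_s tends to 1 as s → e.

The field of u(t)u(s⁻¹t)\* at x is

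φ(κ(s,x)γ) φ(γ)\*,  where γ = κ(s⁻¹t, t⁻¹sx).

On X_s it equals 1 for every t. So ψ(s)_x = 1 almost everywhere on X_s, and ψ(s) → 1 strongly as s → e. It follows that ρ(s)Jv → Jv. Hence ρ is strongly continuous on 𝒦. In particular 𝒦 is separable, so it is a module.

*Cutting down.* Define

Π = JJ\*,  B = 𝔼_s ρ(s)Πρ(s)\*,  P = 1_{[1/2,1]}(B).

The projection P has degree e and commutes with ρ(S). Moreover P ≤ 2B and 1 − P ≤ 2(1 − B). By (3) for the trace norm, tr B_x ≤ n. So P𝒦 has rank at most 2n.

Let T = PJ: H₀ → P𝒦. Since J\*BJ = 𝔼_s ψ(s)ψ(s)\*, inequality (7) gives

⦀1 − T\*T⦀ = ⦀J\*(1−P)J⦀ ≤ 2⦀J\*(1−B)J⦀ ≤ 4ε.

Using (2) twice, we also get

⦀P − TT\*⦀ = ⦀(1−Π)P(1−Π)⦀

  ≤ 2 sup_s ⦀(1−Π)ρ(s)JJ\*ρ(s)\*(1−Π)⦀

  = 2 sup_s ⦀1 − ψ(s)\*ψ(s)⦀ ≤ 4ε.

Next, ψ(s) − T\*ρ(s)T = J\*(1−P)ρ(s)(1−P)J. By the inequality in (2), this has norm at most 4ε. So ⦀T\*ρ(s)T − u(s)⦀ ≤ 5ε. Finally,

ρ(s)T − Tu(s) = (P − TT\*)ρ(s)T + T(T\*ρ(s)T − u(s))

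has norm at most 9ε. ∎

## 6. Proof of Theorem B

*Matching the corrections.* Proposition 5.1 gives covariant representations ρ_± of S^± on modules H_± of bounded rank, with 9ε-equivalences T_±: H₀ → H_±. The operator R₀ = T₋T₊\* is an 18ε-equivalence between their restrictions to A. With an invariant mean on A, put

R = 𝔼_b ρ₋(b)R₀ρ₊(b)\*.

This degree e contraction intertwines the two representations of A. By (3), ⦀R − R₀⦀ ≤ 18ε. So 1 − R\*R and 1 − RR\* have norm at most 54ε.

Let R = W(R\*R)^{1/2} be the polar decomposition. The partial isometry W has degree e and also intertwines the representations of A. Put Q₊ = W\*W and Q₋ = WW\*. Functional calculus gives

1 − Q₊ ≤ 1 − R\*R,  1 − Q₋ ≤ 1 − RR\*,  ⦀W − R⦀ ≤ ⦀1 − R\*R⦀.

Thus ⦀1 − Q_±⦀ and ⦀W − R₀⦀ are O(ε).

The projection Q_± commutes with ρ_±(A). By Lemmas 2.1 and 3.1, it commutes with all of ρ_±(S^±). So H = Q₊H₊ carries the covariant representations ρ₊ of S⁺ and W\*ρ₋W of S⁻, and they agree on A.

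Let T = Q₊T₊: H₀ → H. The operator WT = WT₊ is within O(ε) of T₋T₊\*T₊, and hence of T₋. Therefore T is an O(ε)-equivalence for both S⁺ and S⁻.

Let ρ̃ be the representation of G̃ given by Proposition 4.1. Write g as a product of |g| elements of Ñ^± and use (6). We obtain

⦀ρ̃(g)T − Tu(p(g))⦀ ≤ O(ε)(1+|g|) for all g ∈ G̃.

*Returning to the lattice.* By Mackey's imprimitivity theorem, a covariant representation of G̃ over G̃/Γ̃ is induced from a unitary representation π of Γ̃. Since H has bounded rank, π has finite dimension m. So we may take H = L²(X; ℂᵐ) and ρ̃(g)_x = π(κ̃(g,x)).

By Fubini's theorem, we can fix x ∈ X with the following properties. The matrix T_x is a contraction, 1 − T_x\*T_x and 1 − T_xT_x\* have norm O(ε), and for almost every g ∈ G̃,

‖π(κ̃(g,x))T_x − T_{gx} φ(p(κ̃(g,x)))‖ ≤ O(ε)(1+|g|).

The map (y,γ) ↦ g = σ̃(y)γσ̃(x)⁻¹ is a bijection X × Γ̃ → G̃ that preserves measure classes. Under it gx = y, κ̃(g,x) = γ and |g| ≤ |γ| + 2r. Since Γ̃ is countable, there is y ∈ X such that

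‖π(γ)T_x − T_y φ(p(γ))‖ ≤ O(ε)(1+|γ|) for all γ ∈ Γ̃.

Take γ = e and use ‖φ(e) − 1‖ ≤ ε. This gives ‖T_x − T_y‖ = O(ε). Hence π and T_x satisfy Theorem B. ∎

## 7. Proof of Theorem C

We use a simple observation. Suppose that π is a representation and ‖π(z) − 1‖ ≤ δ for all z in a normal subgroup. Let Q be the projection onto the vectors fixed by that subgroup. Then Q commutes with π. It lies in the closed convex hull of the operators π(z), so

‖1 − Q‖ ≤ δ.  (8)

**(D) ⇒ (L).** Take π and T from Theorem B. For z ∈ Z,

π(z) − 1 = (π(z) − 1)(1 − TT\*) + (π(z)T − T)T\*

has norm O(ε)(1+|z|). By (D), π(Z) is the image of a fixed finite set of coset representatives. By (8), the projection Q onto the Z-fixed vectors satisfies ‖1 − Q‖ ≤ C′ε, with C′ independent of φ and of the norm.

On the range of Q, the representation π factors through Γ. Evaluating at the lifts λ(γ) shows that QT is a Cε-equivalence from φ to this representation.

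If there is no Hermitian factor, Z is finite. Then (D) holds with the trivial subgroup, and C depends only on G.

**(L) ⇒ (U) and (HS).** Let T be a δ-equivalence from φ to a representation π of dimension m.

A submultiplicative unitarily invariant norm dominates the operator norm. For such a norm, δ < 1 forces m = n. For ‖·‖₂, the kernels of T and T\* show that |m − n| ≤ δ²n. If m < n, add trivial summands to π to reach dimension n.

In both cases write T = W(T\*T)^{1/2} with W an isometry. Then ‖T − W‖ ≤ δ, and so ‖W\*π(γ)W − φ(γ)‖ ≤ 3δ.

**If (D) fails, both (U) and (HS) fail.** Consider the characters of Z that occur in finite-dimensional unitary representations of Γ̃. Tensor products and duals show that they form a subgroup of the compact dual group of Z. If it were finite, the common kernel would give (D). So it is infinite, and hence not discrete.

We can therefore choose nonzero finite-dimensional representations π_j of Γ̃ in which Z acts by characters χ_j ≠ 1, with χ_j → 1. Put φ_j = π_j∘λ on Γ. By Lemma 2.2(4), the elements λ(γ)λ(γ′)λ(γγ′)⁻¹ range over a finite subset of Z. So the defect of φ_j tends to zero in the operator norm, and also in ‖·‖₂.

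Suppose that π′_j is a representation of Γ and W_j is an isometry with

‖W_j\*π′_j(γ)W_j − φ_j(γ)‖₂ ≤ δ_j for all γ ∈ Γ.

Expanding the square gives ‖π′_j(γ)W_j − W_jφ_j(γ)‖₂² ≤ 2δ_j.

Let Γ̃ act on matrices by Y ↦ π′_j(p(γ))Yπ_j(γ)\*. If |γ| ≤ 6r, then γ = λ(p(γ))z with z ∈ Z and |z| ≤ 7r. There are finitely many such z. So these elements γ move the unit vector W_j by at most (2δ_j)^{1/2} + o(1).

The group Z acts by a nontrivial character, so the only invariant vector is zero. Lemma 2.3 gives 1 ≤ (2δ_j)^{1/2} + o(1). Thus liminf δ_j ≥ 1/2. This rules out (HS). It also rules out (U), since the operator norm dominates ‖·‖₂. ∎

## 8. Proof of Theorem A

For permutations, descent from Γ̃ does not need (D). The reason is that a permutation of small support has all its powers of small support. We first have to turn the representation in Theorem B into an action.

We use the theorem of Becker and Chapman [BC]:

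> If Λ is a discrete amenable group and θ: Λ → Sym(n) has defect η, then there is a homomorphism h: Λ → Sym(n′) with n ≤ n′ ≤ (1+O(η))n and sup d(θ,h) = O(η). The constants are absolute.

Identify permutations with their matrices, so that ‖θ − θ′‖₂² = 2d(θ,θ′).

**Lemma 8.1.** Let Λ be any group and π: Λ → U(m) a representation. Let T: ℂⁿ → ℂᵐ be a contraction with ‖1 − TT\*‖₂ ≤ δ. Let θ: Λ → Sym(n) satisfy ‖T\*π(γ)T − θ(γ)‖₂ ≤ δ for all γ. Then there is a homomorphism h: Λ → Sym(n′) with n ≤ n′ ≤ (1+O(δ²))n and sup d(θ,h) = O(δ²). The constants are absolute.

*Proof.* Let L be the closure of π(Λ). It is a compact Lie group. For each k ∈ L, we can choose ϑ(k) ∈ Sym(n) within δ of T\*kT, since this is a closed condition on k. The map ϑ has ‖·‖₂-defect at most 4δ, and so Hamming defect O(δ²). Also d(ϑ(π(γ)), θ(γ)) = O(δ²).

Each element k of the identity component L⁰ lies in a torus, and hence in a countable divisible abelian subgroup. Every action of such a subgroup on a finite set is trivial. Applying [BC] to this subgroup gives d(ϑ(k), id) = O(δ²).

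Evaluate ϑ on coset representatives of L⁰. This gives a map L/L⁰ → Sym(n) of defect O(δ²), whose pullback to L is within O(δ²) of ϑ. Apply [BC] to the finite group L/L⁰, and compose with Λ → L/L⁰. ∎

For a contraction x with domain ℂⁿ, define

ξ(x) = n^{−1/2} Σᵢ xeᵢ ⊗ xeᵢ ⊗ x̄eᵢ,

where x̄ is the entrywise conjugate. Then ξ(xθ) = ξ(x) for θ ∈ Sym(n). An operator y acting on a single tensor factor of ξ(1) gives a vector of length ‖y‖₂. Changing one factor at a time therefore gives

‖ξ(x) − ξ(x′)‖ ≤ 3‖x − x′‖₂.  (9)

**Lemma 8.2.** If y ∈ U(n) and ‖ξ(y) − ξ(1)‖ ≤ δ, then y is within 3δ of a permutation matrix in ‖·‖₂.

*Proof.* Put tᵢ = max_j Re y_{ji}. The columns of y are unit vectors, so

1 − δ²/2 ≤ Re⟨ξ(y), ξ(1)⟩ = (1/n) Σ_{i,j} |y_{ji}|² Re y_{ji} ≤ (1/n) Σᵢ tᵢ.

If tᵢ > 3/4, let θ(i) be an index that attains the maximum. This partial map is injective, because the rows are unit vectors. Extend it to a permutation θ. For every i we have 1 − Re y_{θ(i),i} ≤ 8(1 − tᵢ). Hence

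‖y − θ‖₂² = (2/n) Σᵢ (1 − Re y_{θ(i),i}) ≤ 8δ². ∎

*Proof of Theorem A.* Put δ = √ε. Apply Theorem B to φ with the norm ‖·‖₂. We obtain π and T with errors O(δ).

Let τ = π ⊗ π ⊗ π̄. By (9), for γ ∈ Γ̃,

‖τ(γ)ξ(T) − ξ(T)‖ = ‖ξ(π(γ)T) − ξ(Tφ(p(γ)))‖ ≤ O(δ)(1+|γ|).

By Lemma 2.3, ξ(T) is within O(δ) of an invariant vector. Thus ‖ξ(π(γ)T) − ξ(T)‖ = O(δ) for all γ ∈ Γ̃, independently of |γ|.

Put x = T\*π(γ)T. Apply the contraction T\* to the first two tensor factors and its conjugate to the third. This gives ‖ξ(x) − ξ(T\*T)‖ = O(δ). By (9), ‖ξ(x) − ξ(1)‖ = O(δ).

Also ‖1 − x\*x‖₂ = O(δ), so x is within O(δ) of a unitary. By (9) and Lemma 8.2, x is within O(δ) of a permutation θ(γ).

Lemma 8.1 now gives a homomorphism h̃: Γ̃ → Sym(n′), with n ≤ n′ ≤ (1+O(ε))n, that is uniformly within O(ε) of θ. Comparing with Theorem B,

d(h̃(γ), φ(p(γ))) ≤ O(ε)(1+|γ|)² for all γ ∈ Γ̃.  (10)

Fix a finite generating set of Z, depending only on G. Since d(φ(e), id) ≤ ε, inequality (10) shows that each generator moves O(ε)n points. So the set F of Z-fixed points contains all but O(ε)n points.

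Since Z is central, F is Γ̃-invariant, and the action on F factors through Γ. Let h be this action, extended trivially outside F. Applying (10) to λ(γ) gives d(h(γ), φ(γ)) = O(ε) for all γ ∈ Γ. ∎

## 9. Groups that are not simply connected

An irreducible lattice of rank at least two in a connected linear semisimple Lie group without compact factors, or in a product of isotropic almost simple algebraic groups over local fields, has a finite index subgroup that is a quotient of a lattice treated above [Ma]. The next proposition extends Theorem A and (L) to such lattices. The constants then also depend on the index.

**Proposition 9.1.** Let f: Γ → Λ be a homomorphism whose image has finite index D. If Γ satisfies (L), so does Λ. The same holds for the conclusion of Theorem A.

*Proof.* Here constants may depend on D. Let φ: Λ → U(n) have defect at most δ, and suppose that φ∘f is δ-equivalent to a representation. We claim that φ is O(δ)-equivalent to a representation.

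The group ker f acts within O(δ) of the identity. By (8), there is an O(δ)-equivalence T from φ|_{f(Γ)} to a representation π₀ of f(Γ).

Let π be the representation of Λ induced from π₀, with left coset representatives t₁, …, t_D. Define

Jv = D^{−1/2}(Tφ(tᵢ)\*v)ᵢ.

This is a contraction, and ‖1 − J\*J‖ = O(δ). If γ⁻¹tᵢ = t_jγ₀ with γ₀ ∈ f(Γ), then the i-th component of π(γ)J is D^{−1/2}π₀(γ₀)⁻¹Tφ(t_j)\*. It is within O(δ) of the i-th component of Jφ(γ). So ‖π(γ)J − Jφ(γ)‖ = O(δ).

Average JJ\* over the compact closure of π(Λ), obtaining B. Then B − JJ\* and B − B² have norm O(δ). So the invariant projection P = 1_{[1/2,1]}(B) is within O(δ) of JJ\*. Thus PJ is the required equivalence, which proves the claim and the assertion about (L).

Now let φ: Λ → Sym(n) have defect ε. The conclusion of Theorem A for φ∘f gives the hypothesis of the claim in ‖·‖₂, with δ a constant multiple of √ε. Apply the claim, and then Lemma 8.1. ∎
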